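\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{R})}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Lyapunov exponents of the spectral cocycle]{Lyapunov exponents of the spectral cocycle and the spectrum of translation flows}
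\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the spectral (or twisted) cocycle of translation flows in genus $g\ge 2$. For every ergodic $\SL$-invariant measure we compute the sum of its positive Lyapunov exponents, which turns out to depend only on the stratum, and we show that the top exponent is strictly less than $1/2$. For the Masur--Veech measures we prove that all the exponents are simple and non-zero. We deduce that on every translation surface, in almost every direction, the spectrum has Hausdorff dimension less than one. In genus two the twisted ergodic integrals grow, at almost every frequency, with exponent exactly $2/9$ or $1/4$, according to the stratum.
\end{abstract}

\maketitle

\section{Introduction}

The local behaviour of the spectral measures of a substitution system is governed by the spectral cocycle of Bufetov and Solomyak \cite{BS20}; see also \cite{BGM}. Normalize its exponents so that word lengths grow with exponent $1$. A positive exponent $\chi$ at a given frequency then corresponds to the local dimension $2-2\chi$. At Lebesgue-almost every (a.e.) frequency one has $\chi\le 1/2$, and strict inequality forces the spectrum to be singular. Bufetov and Solomyak \cite{BS22} and Yaari \cite{Yaari} used uniform distribution to bound the pointwise exponent by the exponent of a Haar measure, which in \cite{Yaari} lives on the torus of a minimal rational subspace. The latter exponent is then estimated case by case. Its exact value is available only in special situations, for instance on two letters, where it is a Mahler measure \cite{Sol}.

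The cocycle was introduced in \cite{BS20} for translation flows as well. Here a single substitution is replaced by the sequence of substitutions produced by Rauzy--Veech induction. Forni \cite{Forni22} defined a geometric version, the twisted cocycle, which deforms the Kontsevich--Zorich cocycle by a character of the fundamental group. For the Kontsevich--Zorich cocycle itself there are three fundamental theorems: the exponents of the Masur--Veech measures are non-zero (Forni \cite{Forni02}), they are simple (Avila and Viana \cite{AV07}), and there is a formula for the sum of the positive ones (Eskin, Kontsevich and Zorich \cite{EKZ}). Much less is known after twisting. Rajabzadeh and Safaee proved that the top exponent is positive \cite{RS1}, and that the Lyapunov spectrum is symmetric \cite{RS2}. On the spectral side, a typical flow has H\"older continuous spectral measures for regular functions of zero mean \cite{Forni22,BS21}. Its spectrum is singular by rigidity (cf.\ \cite{Veech}), but that argument gives no upper bound on the dimension.

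In this paper we prove twisted counterparts of all three theorems, together with the strict inequality. For the Masur--Veech measure on any component of a stratum $\Hs(m_1,\dots,m_s)$ of genus $g\ge2$, the exponents $\pm\chi_1,\dots,\pm\chi_{g-1}$ of the twisted cocycle satisfy
\[
\frac12>\chi_1>\dots>\chi_{g-1}>0,\qquad
\chi_1+\dots+\chi_{g-1}=\frac1{12}\sum_{j=1}^s\frac{m_j(m_j+2)}{m_j+1}.
\]
The formula and the bound $\chi_1<1/2$ hold for every ergodic $\SL$-invariant probability measure, provided that the cocycle is restricted to the analogue of Yaari's minimal subspace. In contrast with the untwisted formula, no Siegel--Veech constant appears. As a result we obtain statements about \emph{every} translation surface, and so about every rational billiard, in a.e.\ direction.

After describing the cocycle in Section~\ref{s:cocycle}, we define the minimal subspace in Section~\ref{s:ud} and prove a uniform distribution statement with a dimension bound for the exceptional frequencies. Section~\ref{s:sum} contains the sum formula, obtained from cyclic covers of growing degree, and the strict inequality, which comes down to the fact that the kernel $|x-y|$ has infinite rank. Simplicity is proved in Section~\ref{s:simple}. The cocycle is not locally constant, so the criterion of \cite{AV07} does not apply, and we use instead separating Dehn twists, which fix every character. In Section~\ref{s:flows} we bound the dimension of the spectrum and find the growth rate of twisted ergodic integrals, and Section~\ref{s:examples} gives examples where this rate is explicit.

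\section{The spectral cocycle and twisted cohomology}\label{s:cocycle}

Let $S$ be a closed oriented surface of genus $g\ge2$. A \emph{translation surface} $X$ is a complex structure on $S$ together with a holomorphic one-form $dx+i\,dy$ of area one. The surfaces whose form has zeros of orders $m_1,\dots,m_s$ make up the stratum $\Hs(m_1,\dots,m_s)$, and we put
\[
\kappa=\frac1{12}\sum_{j=1}^s\frac{m_j(m_j+2)}{m_j+1}.
\]
As usual, we pass to a finite cover of the stratum when necessary, so that surfaces have no automorphisms. The group $\SL$ acts on the column $(dx,dy)^t$ and leaves $S$ unchanged. We write $a_t=\operatorname{diag}(e^t,e^{-t})$, denote the rotations by $r_\theta$, and set $e(x)=\exp(2\pi i x)$.

Let $\xi\in\T_S:=H^1(S,\R)/H^1(S,\Z)$. Represent $\xi$ by a closed real one-form and put $\nabla=d-2\pi i\,\xi\wedge{}$. The \emph{twisted cohomology} $V_\xi$ is the space of $\nabla$-closed complex one-forms modulo the $\nabla$-exact ones. The identifications between different choices of representative, and the maps induced by mapping classes, are defined up to scalars of modulus one. These scalars will play no role. The \emph{Hodge norm} $\|v\|_X$ of a class is the least $L^2$ norm of a form representing it, and it is attained by the harmonic representative.

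We use the following standard facts of Hodge theory with coefficients in a flat unitary line bundle (cf.\ \cite{Forni22}). For $\xi\ne0$ we have $V_\xi=V^{1,0}\oplus V^{0,1}$. Both summands have dimension $g-1$ and depend continuously on $(X,\xi)$, and for fixed $\xi$ the space $V^{1,0}$ varies holomorphically with the complex structure. The Hermitian form $\langle\alpha,\alpha'\rangle=i\int\alpha\wedge\overline{\alpha'}$ on $V_\xi$ does not depend on $X$. The two summands are orthogonal for it and for the Hodge inner product, and $\langle v,v\rangle$ equals $\|v\|_X^2$ on the first and $-\|v\|_X^2$ on the second. Consequently,
\begin{equation}\label{e:dual}
\|v\|_X=\max\{|\langle v,v'\rangle| : \|v'\|_X=1\}.
\end{equation}

\begin{definition}
For $z=(X,\xi)$ and $h\in\SL$ put $hz=(hX,\xi)$. For $\xi\neq0$, the \emph{twisted cocycle} $\A_t(z)$ is the identity map from $(V_\xi,\|\cdot\|_X)$ to $(V_\xi,\|\cdot\|_{a_tX})$. Its \emph{pointwise upper exponent} is
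\[
\chi^+(z)=\limsup_{t\to\infty}\frac1t\log\|\A_t(z)\|.
\]
\end{definition}

By \eqref{e:dual}, the singular values of $\A_t(z)$ come in reciprocal pairs. They lie in $[e^{-|t|},e^{|t|}]$, since the $L^2$ norm of a one-form on $a_tX$ is given by
\begin{equation}\label{e:norm}
\|p\,dx+q\,dy\|_{a_tX}^2=e^{-2t}\|p\|_2^2+e^{2t}\|q\|_2^2 .
\end{equation}

Taking twisted periods identifies $V_\xi$ with the space of \emph{crossed homomorphisms}, that is, functions $c:\pi_1(S)\to\C$ with
\begin{equation}\label{e:crossed}
c(bb')=c(b)+e(-\xi(b))\,c(b'),
\end{equation}
modulo the multiples of the function $1-e(-\xi)$.

\begin{remark}
Formula \eqref{e:crossed} is the link with substitutions. Present $X$ by zippered rectangles. Each letter determines a loop that crosses its rectangle vertically and closes up along the base, and these loops freely generate the fundamental group of $S$ with the zeros removed. Rauzy--Veech induction expresses the new loops as words $\zeta(b)$ in the old ones. By \eqref{e:crossed}, the vector $(c(\zeta(b)))_b$ is obtained from $(c(b))_b$ by the matrix $\mathscr M_\zeta(\xi)$ of \cite{BS20,Yaari}. Thus the twisted cocycle is a subquotient of the spectral cocycle. The remaining $s+1$ dimensions carry zero exponents \cite{RS2}.
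\end{remark}

\section{The minimal subspace and uniform distribution}\label{s:ud}

Let $\nu$ be an ergodic $\SL$-invariant probability measure on a stratum. By Eskin and Mirzakhani \cite{EM}, its support, after removing a closed invariant null set of self-intersections, is a manifold $\Nn$. In period coordinates $\Nn$ consists of the surfaces of area one for which $[dx]$ and $[dy]$ lie in a real subspace of the relative cohomology, and $\nu$ is in the Lebesgue class. The next definition is modelled on \cite[Section 3]{Yaari}.

\begin{definition}
The \emph{minimal subspace} of $\nu$ is the smallest rational subspace $W\subseteq H^1(S,\R)$ that contains $[dx]$ and $[dy]$ for all the surfaces in a chart of $\Nn$. The subtori $W/(W\cap H^1(S,\Z))$ of $\T_S$ form a flat bundle over $\Nn$. We denote by $\hat\nu$ the measure on this bundle that projects to $\nu$ and is Haar on the fibres.
\end{definition}

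The measure $\hat\nu$ is $\SL$-invariant. For a Masur--Veech measure, $W=H^1(S,\R)$. Write $\mu_{z,T}=\frac1T\int_0^T\delta_{a_tz}\,dt$, and say that the orbit of $z$ is \emph{uniformly distributed} (u.d.) if $\mu_{z,T}\to\hat\nu$ weakly. Similarly, $X\in\Nn$ is \emph{generic} if its $a_t$-orbit is uniformly distributed with respect to $\nu$.

\begin{proposition}\label{p:ud}
For every weak neighbourhood $\U$ of $\hat\nu$ there is $D<1$ with the following property. Let $X\in\Nn$ be generic, let $\xi_0\in W$ and $\rho\in\R$, and put $z_\omega=(X,\xi_0+\omega[\rho\,dx+dy])$. Then for all $\omega\in\R$ outside a set of Hausdorff dimension at most $D$, we have $\mu_{z_\omega,T}\in\U$ for all large $T$. In particular, the orbit of $z_\omega$ is u.d.\ for a.e.\ $\omega$.
\end{proposition}

\begin{proof}
By the Stone--Weierstrass theorem, we may assume that $\U$ is defined by finitely many test functions $F(Y,\xi)=\varphi(Y)e(\xi(\mathbf h))$. Here $\varphi$ is continuous, $|\varphi|\le1$, the support of $\varphi$ is a compact subset of a chart, and $\mathbf h\in H_1(S,\Z)$. If $\mathbf h$ vanishes on $W$, the averages of $F$ converge to $\int F\,d\hat\nu$ because $X$ is generic.

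Otherwise $\int F\,d\hat\nu=0$. By the minimality of $W$, the period $\int_{\mathbf h}dy$ vanishes only on a closed null subset of the chart. Cutting $\varphi$ off near this subset produces an error bounded by a continuous function on $\Nn$ with arbitrarily small integral. We may therefore assume that the period does not vanish on the support of $\varphi$. Then
\[
F(a_tz_\omega)=c_t\,e(\omega b_t),\qquad |c_t|\le1,\qquad C^{-1}e^t\le|b_t|\le Ce^t
\]
for all large $t$, where $C$ depends only on $F$ (put $b_t=e^t$ when $c_t=0$).

We now use the classical Riesz product estimate for lacunary sums. Choose $\ell$ with $e^\ell\ge4C^2$, and a positive continuous $k\in L^1(\R)$ whose Fourier transform is supported in $[-1,1]$. For $0\le r<\ell$ put $x_j=\operatorname{Re}F(a_{r+j\ell}z_\omega)$. We have $e^{\eps x_j}\le\cosh\eps+x_j\sinh\eps$. Multiply these inequalities, omitting boundedly many initial ones, and expand. The moduli of the frequencies $b_{r+j\ell}$ increase by a factor of at least $4$, so every non-constant term has a frequency outside $[-1,1]$. Thus $\int\exp(\eps\sum_{j<N}x_j)\,k\,d\omega=O(e^{N\eps^2/2})$. Averaging over $r$ and applying Jensen's inequality, we get
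\[
\int\exp\big(\eps N\operatorname{Re}\mu_{z_\omega,T}(F)\big)\,k(\omega)\,d\omega=O(e^{N\eps^2/2}),\qquad T=N\ell .
\]

In a bounded interval, the set where $\operatorname{Re}\mu_{z_\omega,T}(F)>\eps$ therefore has measure $O(e^{-N\eps^2/2})$. The function $\omega\mapsto\mu_{z_\omega,T}(F)$ has Lipschitz constant $O(e^T/T)$. Hence the set where its real part exceeds $2\eps$ is covered by $O(e^{T-N\eps^2/2})$ intervals of length $e^{-T}$. The points lying in infinitely many of these sets form a set of dimension at most $1-\eps^2/(2\ell)$. It remains to apply this to $\pm F$ and $\pm iF$, with $\eps$ small in terms of $\U$.
\end{proof}

Since $\xi_0$ is arbitrary, Fubini's theorem shows that $\hat\nu$-a.e.\ orbit is u.d., so $\hat\nu$ is ergodic for $a_t$. The twisted cocycle therefore has constant Lyapunov exponents $\pm\chi_1,\dots,\pm\chi_{g-1}$, where $\chi_1\ge\dots\ge\chi_{g-1}\ge0$. We call them the \emph{twisted exponents of $\nu$}. For $1\le k\le g-1$, Kingman's theorem gives
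\begin{equation}\label{e:inf}
\chi_1+\dots+\chi_k=\inf_{\tau>0}\frac1\tau\int\log\|{\wedge^k}\A_\tau\|\,d\hat\nu .
\end{equation}
The integrand takes values in $[0,k\tau]$ and is continuous off the closed null set $\{\xi=0\}$. Cutting $[t',t]$ along a progression of step $\tau$, and averaging over the progressions, we also find that for $0\le t'\le t$,
\begin{equation}\label{e:sub}
\log\|{\wedge^k}\A_{t-t'}(a_{t'}z)\|\le\frac t\tau\int\log\|{\wedge^k}\A_\tau\|\,d\mu_{z,t}+2k\tau .
\end{equation}
As in \cite{BS22,Yaari}, these two formulas bound the growth along u.d.\ orbits.

\section{The sum of the exponents and the top exponent}\label{s:sum}

Here is the first main result.

\begin{theorem}\label{t:sum}
Let $\nu$ be an ergodic $\SL$-invariant probability measure on a stratum of genus $g\ge2$. Its twisted exponents satisfy
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\chi_1+\dots+\chi_{g-1}=\kappa$;
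\item $\chi_1<1/2$.
\end{enumerate}
\end{theorem}

For part (a) we need the untwisted formula. Let $N(X,R)$ be the total area of the maximal cylinders of $X$ with circumference at most $R$. The \emph{Siegel--Veech constant} $c(\nu)=(\pi R^2)^{-1}\int N(X,R)\,d\nu$ is finite and independent of $R>0$.

\begin{theorem}[{Eskin, Kontsevich and Zorich \cite[Theorem 1]{EKZ}}]\label{t:EKZ}
The sum of the positive exponents of the Kontsevich--Zorich cocycle on $H^1(S,\R)$ with respect to $\nu$ is $\kappa+\frac{\pi^2}3c(\nu)$.
\end{theorem}

The hypotheses made in \cite{EKZ} hold for every ergodic $\nu$ by \cite{EM,AMY13}. By linearity, the theorem also gives the average of this sum for a finite convex combination of ergodic measures.

We will use two lemmas. The first is the twisted form of the formula of Kontsevich \cite{Kon} and Forni \cite{Forni02}.

\begin{lemma}\label{l:KF}
There is a continuous function $\Phi$ on $\{(X,\xi):\xi\ne0\}$, with $0\le\Phi\le g-1$, such that uniformly in $z$ and $t\ge0$,
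\begin{equation}\label{e:KF}
\int_0^{2\pi}\log\|{\wedge^{g-1}}\A_t(r_\theta z)\|\,d\theta=\int_0^{2\pi}\!\!\int_0^t\Phi(a_{t'}r_\theta z)\,dt'\,d\theta+O(1).
\end{equation}
\end{lemma}

\begin{proof}
The complex structures of the surfaces $a_tr_\theta X$ form a holomorphic family over the unit disc, with parameter $w$, $|w|=\tanh t$. The space $V^{1,0}(w)$ is positive for $\langle\cdot,\cdot\rangle$. Hence it is the graph of a strict contraction $Z(w):V^{1,0}(0)\to V^{0,1}(0)$, where $Z$ is holomorphic and $Z(0)=0$. Define
\[
\Phi(z)=\tr\big(Z'(0)^*Z'(0)\big),\qquad u(w)=-\tfrac12\log\det\big(I-Z(w)^*Z(w)\big).
\]
The Schwarz lemma gives $\Phi\le g-1$, and $\Phi$ is continuous by Cauchy's formula.

Write the singular values of $Z(w)$ as $\tanh s_j$, and choose orthonormal bases in which $Z(w)$ is diagonal. This splits $V_\xi$ into planes. In the $j$-th plane, the vectors $(\cosh s_j,\sinh s_j)$ and $(\sinh s_j,\cosh s_j)$ are orthonormal for the Hodge norm at $w$. So $\A_t(r_\theta z)$ has singular values $e^{\pm s_j}$, and
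\[
\log\|{\wedge^{g-1}}\A_t(r_\theta z)\|=\sum_j s_j=\sum_j\log\cosh s_j+O(1)=u(w)+O(1).
\]

Let $\Delta$ be the Laplacian of the metric $|dw|/(1-|w|^2)$. Expanding at the origin gives $\Delta u(0)=2\Phi(z)$. Now $\det(I-Z^*Z)$ is the Gram determinant of a holomorphic frame of $V^{1,0}$, and a change of frame changes $u$ by a harmonic function. Thus $\Delta u=2\Phi$ on the whole disc. The averages over the circles $|w|=\tanh t$ then satisfy
\[
\bar u''+2\coth(2t)\,\bar u'=2\bar\Phi .
\]
Multiplying by $\sinh 2t$ and integrating shows that $0\le\bar u'\le(g-1)\tanh t$. Integrating the equation itself now gives $\bar u(t)=\int_0^t\bar\Phi+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sum}\textup{(a)}]
Let $\mu$ be any $\SL$-invariant probability measure on $\{\xi\neq0\}$. Integrating \eqref{e:KF} shows that the $\mu$-average of the sum of the positive twisted exponents is $\int\Phi\,d\mu$. For a prime $p$, let $\hat\nu_p$ be the measure that projects to $\nu$ and is uniform on the points of order $p$ in each fibre of our torus bundle. Riemann sums and bounded convergence give
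\begin{equation}\label{e:riemann}
\int\Phi\,d\hat\nu_p\longrightarrow\int\Phi\,d\hat\nu=\chi_1+\dots+\chi_{g-1}\qquad(p\to\infty).
\end{equation}

A point $\xi$ of order $p$ defines a connected unramified cyclic cover $Y\to X$ of degree $p$. We rescale $Y$ to area one and denote by $\nu_p$ the resulting image of $\hat\nu_p$. It is $\SL$-invariant, with finitely many ergodic components. Each zero of $X$ has $p$ preimages of the same order, so the constant of the stratum of $Y$ is $p\kappa$. The deck group gives a decomposition
\[
H^1(Y,\C)=H^1(X,\C)\oplus\bigoplus_{j=1}^{p-1}V_{j\xi},
\]
which is orthogonal and respects the Hodge norms up to a constant factor. Multiplication by $j$ preserves $\hat\nu_p$. Applying Theorem~\ref{t:EKZ} to $\nu_p$ and to $\nu$, and subtracting, we obtain
\begin{equation}\label{e:p}
(p-1)\int\Phi\,d\hat\nu_p=(p-1)\kappa+\frac{\pi^2}3\big(c(\nu_p)-c(\nu)\big).
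\end{equation}

It remains to show that $c(\nu_p)=o(p)$. Consider a cylinder of $X$ with core curve $b$ and circumference $w$. Its preimage in $Y$ has the same area. The preimage is one cylinder of circumference $w\sqrt p$ if $\xi(b)\ne0$, and consists of $p$ cylinders of circumference $w/\sqrt p$ if $\xi(b)=0$. Taking $R=p^{-1/2}$, we get
\[
\frac{\pi c(\nu_p)}p\le\int N(X,1/p)\,d\nu+\int\sum_{w\le1,\ \xi(b)=0}\operatorname{area}\,d\hat\nu_p ,
\]
where the sum runs over the cylinders of $X$. The first term is $\pi c(\nu)/p^2$. A core curve has a non-zero period, so it does not vanish on $W$. For all large $p$, the proportion of points $\xi$ of order $p$ with $\xi(b)=0$ is therefore less than $1/p$. The sum is at most $N(X,1)$, so the second term tends to zero by dominated convergence. The claim follows from \eqref{e:riemann} and \eqref{e:p}.
\end{proof}

The second lemma is a geometric version of the Parseval estimate behind the bound $\chi\le1/2$ for substitutions.

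\begin{lemma}\label{l:L2}
For every compact $K\subset\Nn$ there is $C$ such that
\[
\int\|\A_t(X,\xi)\|^2\,d\xi\le Ce^t
\]
whenever $t\ge0$ and $X,a_tX\in K$. The integral is over the torus of $W$.
\end{lemma}

\begin{proof}
Take the Delaunay triangulations of $X$ and $a_tX$. Each has bounded geometry in its own metric. Integrating harmonic forms over the dual edges, we see that a class of Hodge norm one is Poincar\'e dual to a twisted cycle on the edges whose coefficients are bounded uniformly in $\xi$. By \eqref{e:dual},
\[
\|\A_t(X,\xi)\|\le C+C\sum_{\ell,\ell'}|I_{\ell,\ell'}(\xi)| .
\]
Here $\ell,\ell'$ run over the non-parallel pairs of edges of the two triangulations, $I_{\ell,\ell'}$ is the twisted count of their interior crossings, and the constant term accounts for the intersections at the zeros.

Fix one crossing $x_0$. Then $|I_{\ell,\ell'}(\xi)|=|\sum_x e(\xi(b_x))|$, where the loop $b_x$ goes from $x_0$ to the crossing $x$ along $\ell$ and returns along $\ell'$. As $\ell$ and $\ell'$ are not parallel, the loops $b_x$ have distinct periods, so they define distinct characters of the torus of $W$. Hence $\int|I_{\ell,\ell'}|^2d\xi$ is the number of crossings. This is $O(e^t)$, because $\ell'$ has length $O(e^t)$ on $X$.
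\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sum}\textup{(b)}]
Write $V_\xi=E(z)\oplus E'(z)$, where $E$ is the Oseledets space of $\chi_1$ and $E'$ is the sum of the others, and let $k=\dim E$. Fix a compact $K\subset\Nn$ of positive measure. Induce the map $a_1$ on the part of the bundle above $K$, and let $t_n=t_n(X)$ be the return times. Let $s_1,\dots,s_k$ be the singular values of $e^{-t_n/2}\A_{t_n}|_E$. Integrating over the induced system, we have
\[
\int s_j^2\le C,\qquad\sum_j\int\log s_j=k\Big(\chi_1-\frac12\Big)\int t_n ,
\]
by Lemma~\ref{l:L2} and the ergodic theorem respectively. So $\chi_1\le1/2$. Suppose that $\chi_1=1/2$. Then $\int|\log s_j|$ is bounded independently of $n$.

We first deduce, by a standard argument for bounded cocycles, that $E$ carries a measurable Hermitian metric $P$ with
\begin{equation}\label{e:P}
P(\pm a_tz)=e^tP(z).
\end{equation}
The maps $(z,P)\mapsto(\pm a_tz,e^tP)$ act by fibrewise isometries on the bundle of Hermitian metrics on $E$, whose fibres are symmetric spaces of non-positive curvature. Under the iterates of the induced map, the Hodge metric stays at bounded $L^1$ distance from itself. The Krylov--Bogolyubov procedure gives an invariant probability measure on this bundle over the induced system. Spread it along the $a_1$-orbits and average over $\pm a_t$, $0\le t\le1$. Since $a_1$ is ergodic for $\nu$, the result is an invariant measure that projects to $\hat\nu$. A probability measure on a fibre has a canonical centre, namely the circumcentre of the set of centres of the smallest closed balls of mass at least $2/3$. These centres form the required section $P$.

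Extend $P(z)$ to a semidefinite form on $V_\xi$ with kernel $E'(z)$. Put $Q(z)=\sum_j v_j\otimes\bar v_j$, where $v_1,\dots,v_k$ is a $P(z)$-orthonormal basis of $E(z)$. Then $Q(\pm a_tz)=e^{-t}Q(z)$ and $\tr(P(z)Q(z))=k$.

Next we apply Mautner's argument. Let $h_x=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$, so that $a_th_x=h_{xe^{-2t}}a_t$. The space $E'$ is determined by forward growth rates, and hence $E'(h_xz)=E'(z)$. Let $d_x(z)$ be the distance between $P(h_xz)$ and $P(z)$, viewed as metrics on $V_\xi/E'(z)$. By \eqref{e:P}, $d_x(z)=d_{xe^{-2t}}(a_tz)$. Since $d_x\to0$ in measure as $x\to0$, we conclude that $P(h_xz)=P(z)$ a.e. In the same way, letting $t\to-\infty$, we find that $E$ and $Q$ are invariant under the upper triangular unipotent group.

Fix a typical $z$. We have shown that, for a.e.\ $h\in\SL$, the form $P(hz)$ is a function of the first row of $h$, and $Q(hz)$ is a function of the second row. Both functions are even and positively homogeneous of degree one. If the rows are $c_1(1,x)$ and $c_2(1,y)$, we may thus write $P(hz)=|c_1|P_x$ and $Q(hz)=|c_2|Q_y$. Since $c_1c_2(y-x)=1$,
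\[
\tr(P_xQ_y)=k|x-y|\qquad\text{for a.e.\ }(x,y)\in\R^2 .
\]
The functions $y\mapsto\tr(P_xQ_y)$ lie in a space of dimension at most $(2g-2)^2$. On the other hand, the functions $y\mapsto|x-y|$ are linearly independent. This is a contradiction.
\end{proof}

\section{Simplicity of the exponents}\label{s:simple}

The second main result concerns typical surfaces.

\begin{theorem}\label{t:simple}
For the Masur--Veech measure on any connected component of a stratum of genus $g\ge2$,
\[
\chi_1>\chi_2>\dots>\chi_{g-1}>0 .
\]
\end{theorem}

We begin by recalling the coding of the flow $a_t$. Fix a permutation in a Rauzy class of the component. The zippered rectangles over it are marked by a single surface $S$, and each loop $\gamma$ of the Rauzy diagram based at this permutation determines a mapping class of $S$. Let $\Gamma$ be the group generated by these mapping classes.

By \cite[Section 4]{AGY}, a finite cover of the flow is a suspension, with integrable roof, over an invertible map of a product $\Xi^+\times\Xi^-$. Here $p\in\Xi^+$ and $q\in\Xi^-$ are the projective classes of the length data and of the suspension data. The invariant probability measure is equivalent to Lebesgue measure, and the following hold up to null sets.
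\begin{enumerate}[label=(\roman*)]
\item The marked surfaces $(p,q)$ form a precompact set.
\item There are a countable set $\mathcal L$ of loops and partitions $\Xi^+=\bigsqcup_{\gamma\in\mathcal L}\gamma^{-1}\Xi^+$ and $\Xi^-=\bigsqcup_{\gamma\in\mathcal L}\gamma\,\Xi^-$. For $p\in\gamma^{-1}\Xi^+$, the return map is the change of marking $(p,q)\mapsto(\gamma p,\gamma q)$. The forward itinerary determines $p$, and the backward itinerary determines $q$.
\item There is $\gamma_*\in\mathcal L$ such that every loop of the form $\gamma_*\gamma\gamma_*$ is a concatenation of elements of $\mathcal L$. In particular, $\mathcal L$ generates $\Gamma$.
\end{enumerate}
Equip each $V_\xi$ with the Hodge norm of one fixed complex structure. By (i), the maps $\gamma:V_\xi\to V_{\gamma\xi}$ form a log-integrable cocycle over
\[
F(p,q,\xi)=(\gamma p,\gamma q,\gamma\xi),
\]
whose exponents are the $\pm\chi_j$ multiplied by the mean return time. We quote two more results.

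\begin{theorem}[Avila, Matheus and Yoccoz \cite{AMY18}; Guti\'errez-Romo \cite{GR}]\label{t:dense}
The image of $\Gamma$ in $\Sp(H^1(S,\R))$ is Zariski dense.
\end{theorem}

In particular $\Gamma$ has no finite orbit on $H_1(S,\Z)\setminus\{0\}$, so it acts ergodically on $\T_S$.

\begin{theorem}[Ledrappier \cite{Led}; see also \cite{AV10}]\label{t:Led}
Let $F$ be an invertible transformation of a standard probability space, preserving the measure. Let $\mathcal B$ be a $\sigma$-algebra with $F^{-1}\mathcal B\subseteq\mathcal B$ whose iterates generate. Let $M$ be a $\mathcal B$-measurable matrix cocycle with $\log\|M^{\pm1}\|$ integrable, all of whose exponents coincide. Then every invariant probability measure on the projective bundle that projects to the given measure has a $\mathcal B$-measurable disintegration.
\end{theorem}

The complex case follows from the real one by lifting measures on $\mathbb P(\C^k)$ to circle-invariant measures on $\mathbb P(\R^{2k})$.

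We now produce elements of $\Gamma$ that act on a single fibre $V_\xi$. Let $b_1$ and $b_2$ be the last letters of the top and bottom rows of our permutation. Repeating the top Rauzy move until the permutation recurs gives the substitution $b\mapsto bb_1$ on the letters that follow $b_1$ in the bottom row, and fixes the other letters. The affected loops are exactly those crossed by a copy of $b_1$ pushed to its right, and so this is a Dehn twist about $b_1$ (cf.\ \cite{AMY18}). The bottom moves likewise give a Dehn twist about $b_2$. The curves $b_1,b_2$ cross once. By the chain relation \cite[Proposition 4.12]{FM}, $\Gamma$ contains the twist about the boundary $\delta_0$ of the one-holed torus that they fill. Hence it contains the twist about every $\delta\in\Gamma\delta_0$.

Let such a curve $\delta=[b,b']$ bound a one-holed torus $S_1$, with complement $S_2$. The twist conjugates $\pi_1(S_1)$ by $\delta$ and fixes $\pi_1(S_2)$, so it fixes every $\xi$. By \eqref{e:crossed}, it acts on $V_\xi$ as $I+N_\delta$, where
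\begin{equation}\label{e:N}
\begin{gathered}
N_\delta c=c(\delta)\,c_\delta,\\
c(\delta)=\big(1-e(-\xi(b'))\big)c(b)-\big(1-e(-\xi(b))\big)c(b'),
\end{gathered}
\end{equation}
and $c_\delta$ is the crossed homomorphism equal to $1-e(-\xi)$ on $\pi_1(S_1)$ and to $0$ on $\pi_1(S_2)$. Since $c_\delta(\delta)=0$, we have $N_\delta^2=0$.

Let $G_\xi$ be the group generated by all $I+tN_\delta$ with $t\in\R$ and $\delta\in\Gamma\delta_0$. Any finite subset of $G_\xi$ lies in the image of a polynomial map $\R^n\to G_\xi$. Thus a product of real polynomials vanishes on $G_\xi$ only if one of the factors does.

\begin{lemma}\label{l:G}
For a.e.\ $\xi\in\T_S$ the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Some element of $G_\xi$ has $2g-2$ eigenvalues of distinct moduli.
\item For any complex subspaces $U,U'\subseteq V_\xi$ of complementary dimensions, there is $h\in G_\xi$ with $hU\cap U'=0$.
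\end{enumerate}
\end{lemma}

\begin{proof}
We first check both properties for $\Sp(2g-2,\R)$ acting on $\C^{2g-2}$. Property (a) is clear. For (b) we may pass to the Zariski closure $\Sp(2g-2,\C)$. By Borel's fixed point theorem, the orbit closure of $U$ contains a subspace fixed by the upper triangular Borel subgroup. This subgroup contains a unipotent element with one Jordan block, so the subspace is spanned by the first basis vectors. Similarly, the orbit closure of $U'$ contains the span of the last basis vectors. Transversality is an open condition, and (b) follows. By the compactness of the Grassmannians, finitely many group elements suffice for (a) and (b), and so do any small perturbations of them.

Now let $\xi=\eps\eta$, with $\eta\in H^1(S,\R)$ non-zero and $\eps\to0$. Identify a crossed homomorphism with its values on standard generators, that is, with a point of $H^1(S,\C)$. We have $(1-e(-\xi))/(2\pi i\eps)\to\eta$. The crossed homomorphisms form the hyperplane defined by the surface relation, and by the commutator formula in \eqref{e:N} this hyperplane tends to the symplectic complement of $\eta$. So the spaces $V_{\eps\eta}$ extend to a continuous vector bundle in $(\eps,\eta)$, with fibre $(\eta^\perp/\R\eta)\otimes\C$ at $\eps=0$. By \eqref{e:N}, the \emph{real} multiple $(2\pi i\eps)^{-2}N_\delta$ of $N_\delta$ extends continuously as well, with limit
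\begin{equation}\label{e:limit}
c\longmapsto\pm(c\cdot\eta_\delta)\,\eta_\delta .
\end{equation}
Here the dot is the intersection form, and $\eta_\delta$ is the symplectic projection of $\eta$ to the plane of classes supported on $S_1$.

Every $w\in\eta^\perp\setminus\R\eta$ is the projection of $\eta$ to some symplectic plane. Indeed, $w$ and $\eta-w$ are independent and orthogonal, so they belong to different pairs of a symplectic basis. By Theorem~\ref{t:dense}, the vectors $\eta_\delta$ are therefore Zariski dense in $\eta^\perp$. The Lie algebra of $\Sp(\eta^\perp/\R\eta)$ is the symmetric square of $\eta^\perp/\R\eta$, so it is spanned by the maps \eqref{e:limit}. Their one-parameter groups thus generate $\Sp(\eta^\perp/\R\eta)$.

It follows that each element of this group is a limit of elements of $G_{\eps\eta'}$ as $(\eps,\eta')\to(0,\eta)$. By the first paragraph, (a) and (b) hold on a non-empty open subset of $\T_S$. Both properties are $\Gamma$-invariant, so they hold a.e.
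\end{proof}

For a complex vector space $U$, let $\Herm(U)$ be the real span of the tensors $u\otimes\bar u$. The next lemma passes from the loops in $\mathcal L$ to the group $G_\xi$.

\begin{lemma}\label{l:Z}
Let $\Psi(q,\xi)$ be a measurable family of finite subsets of $\mathbb P\Herm(\wedge^lV_\xi)$, with $\Psi(\gamma q,\gamma\xi)=\gamma\Psi(q,\xi)$ a.e.\ for all $\gamma\in\mathcal L$. Let $J_n(\xi)$ be the space of real homogeneous polynomials of degree $n$ that vanish on $\Psi(q,\xi)$ for a.e.\ $q$. Then $J_n(\xi)$ is $G_\xi$-invariant for a.e.\ $\xi$.
\end{lemma}

\begin{proof}
For $\gamma\in\mathcal L$ we have $\gamma\,\Xi^-\subseteq\Xi^-$, so $\gamma^*J_n(\gamma\xi)\subseteq J_n(\xi)$. Since $\gamma$ preserves Haar measure, the dimensions of the two sides have the same integral, and equality holds a.e. By (iii) it then holds for all $\gamma\in\Gamma$. In particular, $J_n(\xi)$ is invariant under $I+tN_\delta$ for $t\in\Z$. This is a polynomial condition on $t$, so it holds for all real $t$.
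\end{proof}

\begin{proof}[Proof of Theorem \ref{t:simple}]
The Lyapunov spectrum is symmetric and $\dim V_\xi$ is even, so it suffices to show that all the Oseledets spaces are lines. Suppose that one of them, $E$, has dimension $k\ge2$. Write $V_\xi=E^+\oplus E\oplus E^-$, where $E^+$ and $E^-$ collect the larger and the smaller exponents. The spaces $E^+$ and $E^+\oplus E$ depend only on $(q,\xi)$, while $E^-$ and $E\oplus E^-$ depend only on $(p,\xi)$.

Since $\mathbb PE$ is compact, it carries an invariant measurable family of probability measures $m(p,q,\xi)$. Apply Theorem~\ref{t:Led} to $F$ and the $\sigma$-algebra of $(p,\xi)$, and then to $F^{-1}$ and the $\sigma$-algebra of $(q,\xi)$. We obtain:
\begin{equation}\label{e:su}
\begin{gathered}
\text{as a measure on }\mathbb P((E\oplus E^-)/E^-),\ m\text{ depends only on }(p,\xi);\\
\text{as a measure on }\mathbb P((E^+\oplus E)/E^+),\ m\text{ depends only on }(q,\xi).
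\end{gathered}
\end{equation}
Let $j$ be the least dimension of a subspace of $E$ with positive $m$-measure. By \eqref{e:su}, $j$ is a function of $\xi$ alone. It is $\Gamma$-invariant, and hence constant.

Suppose first that $j<k$. Distinct $j$-dimensional subspaces meet in null sets, so the largest mass of such a subspace is attained by finitely many of them, $B_1,\dots,B_n$. The set $\{E^+\oplus B_i\}$ depends only on $(q,\xi)$, and the set $\{B_i\oplus E^-\}$ only on $(p,\xi)$. Fix a typical $(p,\xi)$. For each member of the second set choose a subspace $U_i$, containing it or contained in it, whose dimension is complementary to $l=\dim E^++j$. The spaces $E^+\oplus B_i$ and $B_i\oplus E^-$ have non-zero intersection and do not span $V_\xi$. Therefore $E^+\oplus B_i$ is not transverse to $U_i$.

Let $\Psi(q,\xi)$ consist of the points $[w\otimes\bar w]$, where $w$ is a Pl\"ucker vector of some $E^+\oplus B_i$, and let $u_i$ be a Pl\"ucker vector of $U_i$. Then $\prod_i|w\wedge u_i|^2$, which is a polynomial in $w\otimes\bar w$, belongs to $J_n(\xi)$. By Lemma~\ref{l:Z}, for a typical $q$ we have $\prod_i|hw\wedge u_i|^2=0$ for all $h\in G_\xi$. So one of the factors vanishes on $G_\xi$, contrary to Lemma~\ref{l:G}(b).

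Suppose now that $j=k$, so that $m$ gives no mass to proper subspaces. Then $m$ determines a Hermitian metric on $E$ up to scale, namely the minimizer of $H\mapsto\int\log(H(v)/\|v\|^2)\,dm$ among the metrics of determinant one. To see that it exists and is unique, restrict to a geodesic $H_t(v)=\sum_i e^{t\lambda_i}|v_i|^2$, $\sum_i\lambda_i=0$. Almost every $v$ has no zero coordinate, so the function is strictly convex and tends to infinity at both ends.

Let $v_1,\dots,v_k$ be an orthonormal basis for this metric, let $\hat v_i$ be the wedge product of all of them except $v_i$, and let $u^\pm$ be Pl\"ucker vectors of $E^\pm$. Put $l=\dim E^++1$. Define $Q\in\Herm(\wedge^lV_\xi)$ and a semidefinite form $P$ on $\wedge^lV_\xi$ by
\[
Q=\sum_i(u^+\wedge v_i)\otimes\overline{(u^+\wedge v_i)},\qquad
P(w)=\sum_i|w\wedge\hat v_i\wedge u^-|^2 .
\]
By \eqref{e:su}, up to scale $Q$ depends only on $(q,\xi)$ and $P$ only on $(p,\xi)$. The endomorphism $QP$ is a multiple of a projection of rank $k$, so
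\begin{equation}\label{e:conf}
k\,\tr\big((QP)^2\big)=(\tr QP)^2 .
\end{equation}

Fix a typical $(p,q,\xi)$. By Lemma~\ref{l:Z}, \eqref{e:conf} remains true when $Q$ is replaced by any point of the projective closure of its $G_\xi$-orbit. Let $h_0$ be given by Lemma~\ref{l:G}(a). Let $w_0$ be the wedge product of its $l$ leading eigenvectors, and $w_0'$ that of the others. By Lemma~\ref{l:G}(b), there are $h_1,h_2\in G_\xi$ with $h_2(u^+\wedge v_1)\wedge w_0'\ne0$ and $P(h_1w_0)\ne0$. As $n\to\infty$, the point $h_1h_0^nh_2Q$ converges projectively to $w\otimes\bar w$, where $w=h_1w_0$. For this tensor \eqref{e:conf} reads $kP(w)^2=P(w)^2$, which is impossible since $k\ge2$.
\end{proof}

\begin{remark}
(a) The properties in Lemma~\ref{l:G} are versions of the pinching and twisting conditions of \cite{AV07}. The idea that simplicity can be read off a Zariski closure goes back to Gol'dsheid and Margulis \cite{GM}. For $\xi$ of finite order, the action of mapping classes on $V_\xi$ was studied by Looijenga \cite{Loo}.

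(b) We do not claim simplicity for other invariant measures. For $g\ge3$ we also do not determine the individual exponents.
\end{remark}

\section{Applications to translation flows}\label{s:flows}

Let $\phi_t$ be the vertical flow on $X$. The spectral measure of $f\in L^2(X)$ is defined by $\int(f\circ\phi_t)\bar f=\int e(\omega t)\,d\sigma_f(\omega)$. The \emph{twisted ergodic integrals} and their growth exponent are
\[
I_T(f,\omega)=\int_0^Te(-\omega t)\,f\circ\phi_t\,dt,\qquad
\beta(f,\omega)=\limsup_{T\to\infty}\frac{\log\|I_T(f,\omega)\|_2}{\log T}.
\]
We write $\beta(\omega)$ for the supremum of $\beta(f,\omega)$ over Lipschitz functions $f$. The identity
\[
\|I_T(f,\omega)\|_2^2=\int\frac{\sin^2(\pi T(\omega'-\omega))}{\pi^2(\omega'-\omega)^2}\,d\sigma_f(\omega')
\]
shows, by a dyadic decomposition, that for $0<b<1$,
\begin{equation}\label{e:fejer}
\|I_T(f,\omega)\|_2=O(T^b)\iff\sigma_f(B_r(\omega))=O(r^{2-2b}).
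\end{equation}
So if $0<\beta(f,\omega)<1$, the lower local dimension of $\sigma_f$ at $\omega$ is $2-2\beta(f,\omega)$.

The next proposition relates $\beta$ to the cocycle. Statements of this type appear in \cite{BS20,Forni22}, and the use of Hodge theory follows \cite{Forni22}.

\begin{proposition}\label{p:growth}
Let $X\in\Nn$ and $\rho,\omega\in\R$. Suppose that $\xi=\omega[\rho\,dx+dy]$ is non-zero in $\T_S$, and let $z=(X,\xi)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For every $b>\chi_1$ there is a neighbourhood $\U$ of $\hat\nu$, independent of $z$, such that $\beta(\omega)\le b$ whenever $\mu_{z,T}\in\U$ for all large $T$.
\item If the orbit of $z$ is u.d.\ and $\chi^+(z)>0$, then $\beta(f,\omega)\ge\chi^+(z)$ for some Lipschitz $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Represent $\xi$ by the form $\omega(\rho\,dx+dy)$, so that $\nabla_y=\partial_y-2\pi i\omega$. Write $\|\cdot\|_t$ for $\|\cdot\|_{a_tX}$.

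(a) Fix a small $\eps>0$. By \eqref{e:inf} we can choose $\tau$, a compact set $K\subset\{\xi\ne0\}$ and a neighbourhood $\U$ such that
\[
\mu(K)>1-\eps,\qquad\int\log\|\A_\tau\|\,d\mu<(\chi_1+\eps)\tau\qquad(\mu\in\U).
\]
Let $t_0$ be the first time at which $a_tz\in K$, and let $t_n$ be the first such time not less than $t_{n-1}+1$. Then $t_n-t_{n-1}\le\eps t_n+O(1)$. By compactness there is a uniform Poincar\'e inequality $\|u\|_2\le C\|\nabla u\|_{t_n}$.

Let $f$ be Lipschitz and $\alpha=f\,dy$. Take the orthogonal Hodge decomposition on $a_{t_n}X$,
\[
\alpha=\nabla u_n+\eta_n+\psi_n,
\]
with $\eta_n$ harmonic and $\psi_n=*\nabla w_n$. The form $\nabla\alpha$ is a bounded multiple of the area form, which does not depend on $t$. Hence
\[
\|\psi_n\|_{t_n}^2=\Big|\int\overline{w_n}\,\nabla\alpha\Big|\le C\|w_n\|_2\le C\|\psi_n\|_{t_n},
\]
and $\|\psi_n\|_{t_n}$ is bounded. We also have
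\begin{equation}\label{e:tele}
\eta_n-\eta_{n-1}+\nabla(u_n-u_{n-1})=\psi_{n-1}-\psi_n .
\end{equation}
By \eqref{e:norm}, the class $[\eta_n]-[\eta_{n-1}]$ thus has Hodge norm $O(e^{\eps t_n})$ at time $t_n$. By \eqref{e:sub}, between the times $t_n$ and $t_N$ this norm is multiplied by $O(e^{(\chi_1+\eps)t_N})$. Summing over $n\le N$, and using $N\le t_N$, we get $\|\eta_N\|_{t_N}=O(e^{(\chi_1+3\eps)t_N})$. Then \eqref{e:tele} and the Poincar\'e inequality give $\|u_N\|_2=O(e^{(\chi_1+4\eps)t_N})$.

Comparing the coefficients of $dy$, we find $f=\nabla_yu_N+f_N$, where $\|f_N\|_2\le e^{-t_N}\|\eta_N+\psi_N\|_{t_N}$. Since $I_T(\nabla_yu,\omega)=e(-\omega T)\,u\circ\phi_T-u$,
\[
\|I_T(f,\omega)\|_2\le2\|u_N\|_2+T\|f_N\|_2=O(e^{(\chi_1+4\eps)t_N})\qquad\text{for }T\le e^{t_N}.
\]
Taking the least such $N$ gives $\beta(f,\omega)\le(\chi_1+4\eps)/(1-\eps)$, which is less than $b$ for small $\eps$.

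(b) There are a compact $K\subset\{\xi\ne0\}$ and times $t_n\to\infty$ with $a_{t_n}z\in K$ and $t_{n+1}/t_n\to1$. Choose $v\in V_\xi$ with $\limsup\frac1t\log\|v\|_t=\chi^+(z)$; one vector of any basis will do. Represent $v$ by a smooth closed form $\alpha=f_0\,dx+f\,dy$ that vanishes near the zeros. This is possible because closed forms are exact near the zeros.

Let $t=t_n$. By the same construction and compactness, each class $v'$ with $\|v'\|_t=1$ has a representative $e^tp\,dx+e^{-t}q\,dy$ vanishing near the zeros, such that $p$, $q$ and $e^t\nabla_yp$ are bounded independently of $n$. In particular, $\int(1+e^{2t}(\omega'-\omega)^2)\,d\sigma_p(\omega')\le C$. We have $|\langle v,v'\rangle|\le C+e^t|\int f\bar p|$. The spectral theorem, the Cauchy--Schwarz inequality and \eqref{e:dual} now give
\[
\|v\|_t^2\le C+C\int\frac{d\sigma_f(\omega')}{e^{-2t}+(\omega'-\omega)^2}.
\]
If $\max\{\beta(f,\omega),0\}<b<1$, the right-hand side is $O(e^{2bt})$ by \eqref{e:fejer}. As $\log\|v\|_t$ is Lipschitz in $t$ and $t_{n+1}/t_n\to1$, this yields $\chi^+(z)\le b$, and the claim follows.
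\end{proof}

Eskin, Mirzakhani and Mohammadi \cite{EMM} proved that the orbit closure of any translation surface $X$ is the support of a unique ergodic $\SL$-invariant probability measure $\nu$. Chaika and Eskin \cite[Theorem 1.1]{CE} proved that $r_\theta X$ is generic for this measure for a.e.\ $\theta$. We come to the third main result.

\begin{theorem}\label{t:flows}
Let $X$ be any translation surface of genus $g\ge2$, let $\nu$ be the measure of its orbit closure, and let $\chi_1$ be the top twisted exponent of $\nu$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is $D<1$, depending only on $\nu$, such that for a.e.\ $\theta$ all the spectral measures of the vertical flow on $r_\theta X$ are carried by a set of Hausdorff dimension at most $D$.
\item For a.e.\ $\theta$ and a.e.\ $\omega$, the vertical flow on $r_\theta X$ satisfies
\[
\frac16<\frac{\kappa}{g-1}\le\beta(\omega)\le\chi_1<\frac12 .
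\]
In particular, $\beta(\omega)=\kappa$ if $g=2$.
\item For Masur--Veech-a.e.\ $X$, the vertical flow on $X$ satisfies $\beta(\omega)=\chi_1$ for a.e.\ $\omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) By Theorem~\ref{t:sum}(b) we can fix $b\in(\chi_1,1/2)$. Take $\U$ from Proposition~\ref{p:growth}(a), and then $D$ from Proposition~\ref{p:ud}. If $r_\theta X$ is generic, then $\beta(\omega)\le b$ outside a set of dimension at most $D$. By \eqref{e:fejer}, outside this set the lower local dimension of $\sigma_f$ is at least $2-2b>1$ for every Lipschitz $f$. A finite measure on $\R$ gives no mass to the points where its lower local dimension exceeds $1$. Hence $\sigma_f$ is carried by the exceptional set, and by density the same is true for all $f\in L^2$.

(b) The bound $\beta(\omega)\le\chi_1$ follows from the same two propositions. The first inequality holds because $\sum_jm_j=2g-2$.

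For the remaining inequality, keep the character fixed while the direction varies: let $\xi=\omega[dy]$, with $dy$ the form of $X$, and let $z=(X,\xi)$. In terms of the forms $dx_\theta,dy_\theta$ of $r_\theta X$,
\[
\xi=\omega\cos\theta\,[-\tan\theta\,dx_\theta+dy_\theta].
\]
By Proposition~\ref{p:ud} and Fubini's theorem, for a.e.\ $\omega$ the orbit of $r_\theta z$ is u.d.\ for a.e.\ $\theta$. Fix such an $\omega$, and consider the uniformly bounded functions
\[
L_t(\theta)=\frac1t\log\|{\wedge^{g-1}}\A_t(r_\theta z)\|.
\]
By \eqref{e:KF}, their mean in $\theta$ tends to $\int\Phi\,d\hat\nu=\kappa$. By \eqref{e:inf} and \eqref{e:sub}, $\limsup_tL_t(\theta)\le\kappa$ a.e. Fatou's lemma then forces $\limsup_tL_t(\theta)=\kappa$ a.e., and so $\chi^+(r_\theta z)\ge\kappa/(g-1)$. Proposition~\ref{p:growth}(b) gives the required bound for $r_\theta X$ at the frequency $\omega\cos\theta$, for a.e.\ $(\theta,\omega)$.

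(c) Work in a small chart where all the surfaces share a triangulation by saddle connections. If $X$ and $X'$ have the same relative class $[dx]$, the piecewise affine map between them has lower triangular differentials. It therefore stays uniformly bi-Lipschitz as a map $a_tX\to a_tX'$ for $t\ge0$. So $\chi^+(X,\xi)$ depends only on $[dx]$ and $\xi$, and for a.e.\ $[dx]$ it equals $\chi_1$ for a.e.\ $\xi\in\T_S$.

Given $[dx]$, the absolute class $[dy]$ has an absolutely continuous distribution on the affine hyperplane $[dx]\cdot[dy]=1$. As $\omega$ varies too, $\omega[dy]$ has an absolutely continuous distribution on $H^1(S,\R)$. Hence $\chi^+(X,\omega[dy])=\chi_1$ for a.e.\ $(X,\omega)$, and we conclude by Propositions~\ref{p:ud} and~\ref{p:growth}.
\end{proof}

\begin{remark}
(a) In part (c), and in part (b) for $g=2$, the proof shows that the supremum $\beta(\omega)$ is attained. The functions with a smaller exponent form a linear subspace. Thus $\sigma_f$ has lower local dimension exactly $2-2\chi_1$ at $\omega$ for all Lipschitz $f$ outside a proper subspace, which may depend on $\omega$.

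(b) Together with the H\"older estimates of \cite{Forni22,BS21}, part (a) shows that the continuous spectrum of a Masur--Veech typical flow has Hausdorff dimension strictly between $0$ and $1$.

(c) The theorem concerns a.e.\ direction. It does not give the exponent of an individual pseudo-Anosov substitution, whose $a_t$-orbit is periodic.
\end{remark}

\section{Examples}\label{s:examples}

We finish with some families in which the exponents can be written down or confined to a short interval.

\begin{example}
In genus two there is one positive exponent, and by Theorem~\ref{t:sum},
\[
\chi_1=\frac29\ \text{ on }\Hs(2),\qquad\chi_1=\frac14\ \text{ on }\Hs(1,1),
\]
for every ergodic $\SL$-invariant probability measure. The corresponding local dimensions are $14/9$ and $3/2$. By Theorem~\ref{t:flows}(b), the first value governs the billiard flow, in a.e.\ direction, in every L-shaped table and in the right triangles with an angle $\pi/5$ or $\pi/8$. The second governs the right triangle with an angle $\pi/10$.
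\end{example}

\begin{example}
The results also apply to some $\Z$-actions. Let $R$ be the map of $\R/\Z$ that exchanges three arcs, of arbitrary lengths, by reversing their order. Gluing the top of $\R/\Z\times[0,1]$ to the bottom by $R$ gives a surface in $\Hs(2)$. The flow with velocity $(r,1)$ is the suspension, with roof $1$, of $R_r(x)=R(x+r)$.

Up to bounded errors and unimodular factors, the twisted integrals of $f$ are the twisted Birkhoff sums of $\varphi(x)=\int_0^1e(-\omega t)f(x+rt,t)\,dt$. The functions $\varphi$ arising from Lipschitz $f$ are exactly the Lipschitz functions on the circle. So for a.e.\ $r$ and a.e.\ $\omega$,
\[
\max_{\varphi\ \mathrm{Lipschitz}}\ \limsup_{N\to\infty}\frac1{\log N}\log\Big\|\sum_{n<N}e(-n\omega)\,\varphi\circ R_r^n\Big\|_2=\frac29 .
\]
\end{example}

\begin{example}
For both components of $\Hs(4)$ we have $\chi_1+\chi_2=2/5$, so by Theorem~\ref{t:simple} their Masur--Veech measures satisfy $1/5<\chi_1<2/5$. In the principal stratum $\Hs(1,\dots,1)$ the mean of $\chi_1,\dots,\chi_{g-1}$ is $1/4$ in every genus, and for $g\ge3$ the Masur--Veech measure satisfies $1/4<\chi_1<1/2$.
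\end{example}

\end{document}
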